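\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sn}[1]{\mathbb{S}^{#1}}
\newcommand{\RP}[1]{\mathbb{RP}^{#1}}
\newcommand{\CP}[1]{\mathbb{CP}^{#1}}
\newcommand{\HP}[1]{\mathbb{HP}^{#1}}
\newcommand{\OP}{\mathbb{OP}^{2}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Spectral uniqueness of spheres and projective spaces}
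\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, each compact symmetric space of rank one is determined among all closed connected Riemannian manifolds by the spectrum of its Hodge Laplacian on one-forms. The proof starts by shifting the eigenvalues so that they become perfect squares. The different shifts which this requires can be told apart on any isospectral manifold, and this allows us to recover its heat invariants on functions. We also show that complex projective space of any dimension is determined among K\"ahler manifolds by its spectrum on functions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Whether spheres and projective spaces can be recognized from a Laplace spectrum is one of the oldest questions in spectral geometry. Its study goes back to Berger (see~\cite{bgm}), Patodi~\cite{patodi}, Sakai~\cite{sakai} and Tanno~\cite{tanno73,tanno74}, and recent accounts may be found in the introductions of~\cite{lr,lss}.

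Briefly, let $M$ be a Riemannian manifold of dimension $n$, which will always be closed and connected, but not necessarily orientable. Write $\Spec^p(M)$ for the spectrum, with multiplicities, of the Hodge Laplacian $\Delta_p$ on $p$-forms. Given a model space $X$ and a single degree $p$, the problem is to decide whether $\Spec^p(M)=\Spec^p(X)$ forces $M$ to be isometric to $X$. The classical tool is the expansion
\begin{equation}\label{heat}
\Tr e^{-t\Delta_p}\sim(4\pi t)^{-n/2}\sum_{i=0}^\infty a_i^p(M)\,t^i \qquad (t\to0^+),
\end{equation}
whose coefficients are integrals of curvature invariants. This works when $a_2^p$ is a definite quadratic form in the curvature, which for fixed $p$ happens only in finitely many dimensions.

Using heat invariants, Tanno proved that the round sphere $\sn{n}$ is determined by $\Spec^0$ for $n\leq6$~\cite{tanno73}, and by $\Spec^1$ for $n=2,3$ and $16\leq n\leq93$~\cite{tanno74}. For $\CP{m}$ the question has usually been asked among K\"ahler manifolds only. The same two papers answer it for $p=0$, $m\leq 6$ and for $p=1$, $8\leq m\leq51$, while Li~\cite{li} treated each positive even $p$ with at most two exceptional dimensions. The results valid in all dimensions and among all Riemannian manifolds which are closest to ours are those of Patodi~\cite{patodi} on constant curvature and of Donnelly~\cite{donnelly} on locally symmetric Einstein spaces. Both require the spectra in several degrees at once.

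To see what is lost when only one degree is given, consider $p=1$. The nonzero eigenvalues on functions are those of the exact one-forms, and so $\Spec^0$ is hidden inside $\Spec^1$. On a surface it is found by halving the multiplicities. On $\sn{3}$ the exact and coexact forms have eigenvalues $x^2-1$ and $x^2$, respectively, with $x=2,3,\dots$. On an unknown manifold with this spectrum, however, the eigenvalues carry no labels, and nothing tells us in advance which of them belong to exact forms.

Our purpose here is to recover these labels. Our method shares its first step with the approach used by Cunha and Freitas~\cite{cf} to compute determinants. They shift the eigenvalues by a constant so as to obtain perfect squares, determine the shifted zeta function, and then undo the shift following Voros~\cite{voros}. We apply such a shift to the unknown manifold. On one-forms two or three different shifts are needed, and we show that the corresponding spectral projections are pseudodifferential. In~\cite{cf} the shifted zeta function comes from a recursion in the dimension. That is not available for $M$, and we find its poles instead by Weinstein's averaging method~\cite{weinstein}. The link between such spectra and periodic geodesic flows is due to Duistermaat and Guillemin~\cite{dg}; see also Colin de Verdi\`ere~\cite{cdv} and Zelditch~\cite{zelditch}.

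As a result, we obtain that \emph{each of $\sn{n}$, $\RP{n}$, $\CP{m}$, $\HP{m}$ and $\OP$ is determined by $\Spec^1$ among all Riemannian manifolds, in every dimension} (Theorems~\ref{spherethm} and~\ref{crossthm}). The periodicity of the geodesic flow also gives the topological information which was missing in the K\"ahler problem. We use it to show that \emph{$\CP{m}$ is determined by $\Spec^0$ among K\"ahler manifolds, for every $m$}. The same holds for $\Spec^p$ with any $p$, except possibly for a sparse sequence of pairs $(m,p)$ with $m=48,675,\dots$ (Theorem~\ref{kahlerthm}). We do not settle these pairs, nor the question of whether $\Spec^0$ determines $\sn{n}$ for $n\geq7$.

The paper is organized as follows. Section~\ref{method} describes the method and carries it out for spheres and their quotients. Section~\ref{other} deals with the remaining spaces and with the K\"ahler problem. The curvature identities we need are collected in Appendix~\ref{appheat}, and the eigenvalues of the model spaces are listed in Appendix~\ref{apptable}.

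\section{Description of the method: the case of $\sn{n}$}\label{method}

\subsection{Eigenvalues and their shifts}

Let $\rho=(n-1)/2$. The eigenvalues of the unit sphere on exact and on coexact one-forms are, respectively,
\[
k(k+n-1)=(k+\rho)^2-\rho^2\quad\text{and}\quad (k+1)(k+n-2)=(k+\rho)^2-(\rho-1)^2,
\]
with $k\geq1$. This leads us to consider the series
\[
\Sigma_\beta=\{x^2-\beta \,:\, x\in\rho+\Z,\ x>0\}.
\]
Two series with different values of $\beta$ have only finitely many elements in common. With a view to Section~\ref{other}, we isolate what will be used about the model space $X$.
\begin{itemize}
\item[(H)] The dimension $n$ is at least $4$, and there are $\rho>0$ with $2\rho\in\Z$, a finite set $\B\subset(0,\rho^2]$ containing $\rho^2$, and $\eps\in\{1,2\}$ such that
\[
\Spec^0(X)\subset\Sigma_{\rho^2},\qquad \Spec^1(X)\subset\bigcup_{\beta\in\B}\Sigma_\beta.
\]
Moreover, with finitely many exceptions, the multiplicity of an element of $\Sigma_{\rho^2}$ in $\Spec^1(X)$ is $\eps$ times its multiplicity in $\Spec^0(X)$.
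\end{itemize}
Every manifold of constant curvature one and dimension $n\geq 4$ satisfies (H), with $\B=\{\rho^2,(\rho-1)^2\}$ and $\eps=1$.

\subsection{Wave groups and residues of shifted zeta functions}

All pseudodifferential operators will be classical, $\sigma(P)$ denotes the principal symbol of $P$, and $P\equiv Q$ means that $P-Q$ is smoothing. Let $\Phi^t$ be the geodesic flow on the unit cotangent bundle $S^*M$, and let $\nabla_\Phi$ be the Levi-Civita derivative along its orbits. For the following facts see~\cite{dg,cdv} and, in the case of bundles, \cite{dencker,js}.

\begin{proposition}\label{wave}
Let $A=(\Delta_p+\beta)^{1/2}$ and $A'=(\Delta_q+\beta')^{1/2}$, with $\beta,\beta'>0$, and let $T>0$.
\begin{itemize}
\item[(i)] If $B$ is a pseudodifferential operator of order zero from $p$-forms to $q$-forms, then $B_t=e^{itA'}Be^{-itA}$ is a smooth family of such operators. The value of $\sigma(B_t)$ at $\xi$ is obtained from that of $\sigma(B)$ at $\Phi^t\xi$ by parallel transport.
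\item[(ii)] If $e^{iTA}-c$ is compact for some constant $c$, then $\Phi^T=\mathrm{id}$.
\item[(iii)] If $\Phi^T=\mathrm{id}$, then $e^{iTA}$ is pseudodifferential of order zero. For $p=0$ its principal symbol is $i^\alpha$, where $\alpha$ is the number of conjugate times in $(0,T]$ along a geodesic, counted with multiplicity. This number is the same for all geodesics.
\end{itemize}
\end{proposition}

\begin{thm}[Bott--Samelson, in the form given in~\cite{fls}]\label{bs}
If $n\geq2$ and $\Phi^T=\mathrm{id}$ for some $T>0$, then $\pi_1(M)$ is finite and the universal cover $\tM$ has the integral cohomology ring of a simply connected compact symmetric space of rank one. In particular, $\chi(M)\leq n/2+1$.
\end{thm}

The noncommutative residue of a pseudodifferential operator $P$ is the residue of $\Tr(PA^{-z})$ at $z=0$, and is denoted by $\res P$. It does not depend on $A$, it satisfies $\res(PQ)=\res(QP)$, and it equals $(2\pi)^{-n}$ times the integral over $S^*M$ of the trace of the term of degree $-n$ in the symbol~\cite{wodzicki}.

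When $A=(\Delta_0+\beta)^{1/2}$, the function $\Tr A^{-2s}$ is the shifted zeta function considered in~\cite{cf}. Define the shifted heat invariants by
\begin{equation}\label{shift}
\sum_i b_i(M,\beta)\,t^i=e^{-\beta t}\sum_i a^0_i(M)\,t^i .
\end{equation}
Taking Mellin transforms in~\eqref{heat} gives $\res A^{-(n-1)}=0$ and
\begin{equation}\label{resheat}
\res A^{-(n-2i)}=\frac{2\,b_i(M,\beta)}{(4\pi)^{n/2}\,\Gamma(n/2-i)}\qquad(0\leq 2i<n).
\end{equation}

\subsection{Separating the series}

From here until Theorem~\ref{spherethm} we assume that $X$ satisfies (H) and that $\Spec^1(M)=\Spec^1(X)$. By~\eqref{heat} and~\eqref{a01}, $M$ and $X$ have the same dimension and volume.

\begin{lemma}\label{separate}
On $M$ we have $\Phi^{4\pi}=\mathrm{id}$. For $p=0,1$ and $\beta\in\B$, the spectral projection $\Pi^p_\beta$ of $\Delta_p$ associated with $\Sigma_\beta$ is pseudodifferential of order zero. Furthermore, there is $\beta_M\in\B$ such that $\Sigma_{\beta_M}$ contains all but finitely many eigenvalues of $\Delta_0$.
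\end{lemma}
\begin{proof}
The nonzero eigenvalues of $\Delta_0$ are eigenvalues of $\Delta_1$, and $0\in\Sigma_{\rho^2}$. Hence, for $p=0,1$, each eigenvalue of $\Delta_p$ lies in one of the series. Put $A_\beta=(\Delta_p+\beta)^{1/2}$. The distance from the eigenvalues of $A_\beta$ to $\rho+\Z$ tends to zero, so $e^{4\pi iA_\beta}-1$ is compact. By Proposition~\ref{wave}, $\Phi^{4\pi}=\mathrm{id}$ and this operator is pseudodifferential.

We now observe that
\[
\prod_{\beta'\in\B\setminus\{\beta\}}\big(e^{4\pi iA_{\beta'}}-1\big)=\prod_{\beta'\in\B\setminus\{\beta\}}\big(e^{4\pi i(A_{\beta'}-A_\beta)}-1\big)\,\Pi^p_\beta .
\]
Indeed, $e^{4\pi iA_\beta}=1$ on the eigenspaces belonging to $\Sigma_\beta$, and both sides vanish on all others. Since $A_{\beta'}-A_\beta=(\beta'-\beta)(A_{\beta'}+A_\beta)^{-1}$, each factor in the product on the right is elliptic of order $-1$. Multiplying by a parametrix shows that $\Pi^p_\beta$ is pseudodifferential. Being bounded, it has order zero.

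For $p=0$ the principal symbols of these projections take the values $0$ and $1$ only, and are thus constant on $S^*M$. Their sum is one, so exactly one of them is nonzero. The other projections are compact, and hence of finite rank.
\end{proof}

We do not yet know that $\beta_M=\rho^2$. From now on we write
\[
A=(\Delta_0+\beta_M)^{1/2},\qquad A'=(\Delta_1+\rho^2)^{1/2},\qquad \Pi=\Pi^1_{\rho^2}
\]
for the operators on $M$, and $A_X=(\Delta_0+\rho^2)^{1/2}$ for that on $X$. Then
\begin{equation}\label{periodic}
e^{4\pi iA}\equiv1,\qquad e^{4\pi iA'}\Pi=\Pi .
\end{equation}
By (H), the Dirichlet series $\Tr(\Pi A'^{-z})$ and $\eps\Tr A_X^{-z}$ differ in finitely many terms, so that
\begin{equation}\label{known}
\res(\Pi A'^{-k})=\eps\res A_X^{-k}\qquad(k=1,2,\dots).
\end{equation}
Let $\E$ be the range of $\sigma(\Pi)$. It is a subbundle of the pullback of $T^*M\otimes\C$ to $S^*M$.

\begin{lemma}\label{bundle}
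The bundle $\E$ has rank $\eps$, is preserved by parallel transport along $\Phi^t$, and satisfies $\E_{-\xi}=\overline{\E_\xi}$. If $\beta_M=\rho^2$, then $\xi\in\E_\xi$. If in addition $\eps=1$, then $\Spec^0(M)$ and $\Spec^0(X)$ differ in finitely many eigenvalues only.
\end{lemma}
\begin{proof}
The rank is given by~\eqref{known} with $k=n$. The next two properties hold because $\Pi$ commutes with $e^{itA'}$ and with complex conjugation. The orthogonal projection $P$ onto exact forms is pseudodifferential and commutes with $\Pi$, and $\sigma(P)$ is the projection onto $\C\xi$. If $\beta_M=\rho^2$, then $P-\Pi P$ has finite rank, whence $\xi\in\E_\xi$. If also $\eps=1$, the projection $\Pi-\Pi P$ has zero principal symbol and so has finite rank too. The last assertion now follows from (H).
\end{proof}

\subsection{Relating the shifted zeta functions of $M$ and $X$}

By Theorem~\ref{bs}, $\tM$ is compact. We shall say that $\E$ \emph{splits} if its pullback to $S^*\tM$ is an orthogonal sum of topologically trivial line bundles, each preserved by parallel transport along the flow. The next lemma shows that this is automatic when $\eps=1$.

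\begin{lemma}\label{trivial}
A line subbundle $L$ of the pullback of $T^*\tM\otimes\C$ to $S^*\tM$ is trivial if $L_{-\xi}=\overline{L_\xi}$ for all $\xi$, or if $H^2(\tM;\Z)=0$.
\end{lemma}
\begin{proof}
Since $n\geq4$, the bundle projection induces an isomorphism $H^2(\tM;\Z)\cong H^2(S^*\tM;\Z)$. This settles the second case, and shows that $\xi\mapsto-\xi$ acts trivially on this group. In the first case we thus have $c_1(L)=-c_1(L)$. The group has no torsion, because $\tM$ is simply connected, and so $c_1(L)=0$.
\end{proof}

The following is the main step. Negative powers of $A+s_j$ are understood as parametrices.

\begin{lemma}\label{compare}
Suppose that $\E$ splits, with summands $L_j$, $1\leq j\leq\eps$. Then each $L_j$ has a unit section $u_j$ with $\nabla_\Phi u_j=is_ju_j$ for a real constant $s_j$. For any such sections,
\begin{equation}\label{main}
\eps\res A_X^{-k}=\sum_{j=1}^{\eps}\res\,(A+s_j)^{-k}\qquad(k=1,2,\dots).
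\end{equation}
\end{lemma}
\begin{proof}
We first pass to $\tM$. Pulling back complete symbols lifts pseudodifferential operators, modulo smoothing ones. This respects products and adjoints, and multiplies residues by $|\pi_1(M)|$. The flow on $S^*\tM$ has period $T=4\pi|\pi_1(M)|$, so the operators $e^{iTA}$ and $e^{iTA'}$ of $\tM$ are pseudodifferential. They commute with deck transformations and induce the operators of the same name on $M$, and are therefore lifts of these. Keeping the notation, we deduce from~\eqref{periodic} that, on $\tM$,
\begin{equation}\label{lifted}
e^{iTA}\equiv1,\qquad e^{iTA'}\Pi\equiv\Pi,\qquad [A',\Pi]\equiv0 .
\end{equation}
By Proposition~\ref{wave}~(i) applied to operators of the form $\Pi B$, parallel transport for time $T$ is the identity on $\E$.

Take any unit section $u$ of $L_j$. Then $\nabla_\Phi u=ifu$ with $f$ real, and $\int_0^Tf\circ\Phi^t\,dt$ takes values in $2\pi\Z$. This integral is thus a constant, which we call $Ts_j$. The function $\theta=T^{-1}\int_0^Tt\,f\circ\Phi^t\,dt$ has derivative $f-s_j$ along the flow, and so $u_j=e^{-i\theta}u$ is as required.

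Given such a $u_j$, note that $e^{iTs_j}=1$. Choose an operator $B_j$ of order zero from functions to one-forms with $\sigma(B_j)=u_j$, and set
\[
U_j=\frac1T\int_0^Te^{-is_jt}\,e^{itA'}\,\Pi B_j\,e^{-itA}\,dt .
\]
By Proposition~\ref{wave}~(i) the integrand has principal symbol $u_j$ for all $t$, and hence so does $U_j$. Integrating the $t$-derivative of the integrand and using~\eqref{lifted}, we obtain $A'U_j\equiv U_j(A+s_j)$. By Duhamel's formula $[e^{itA'},\Pi]\equiv0$, and so $\Pi U_j\equiv U_j$.

Let $U=(U_j)_j$, acting on $\C^\eps$-valued functions. Since the $u_j$ are orthonormal, $\sigma(U^*U)$ is the identity. Put $V=GU^*$, where $G$ is a parametrix for $U^*U$. Then $VU\equiv1$ and $V\Pi\equiv V$. The operator $Q=\Pi-UV$ has zero principal symbol and satisfies $Q^2\equiv Q$, so it is smoothing. Writing $\Lambda=\mathrm{diag}(A+s_j)$, we conclude that
\[
\res(A'^{-k}\Pi)=\res(A'^{-k}UV)=\res(U\Lambda^{-k}V)=\res\Lambda^{-k}.
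\]
It remains to divide by $|\pi_1(M)|$ and to use~\eqref{known}.
\end{proof}

\subsection{Recovering the heat invariants and the metric}

We now undo the shift. Suppose that $\E$ splits, and insert the expansion
\[
(A+s)^{-k}\sim A^{-k}-ksA^{-k-1}+\tfrac12k(k+1)s^2A^{-k-2}-\cdots
\]
in~\eqref{main}. Operators of order less than $-n$ have no residue. By~\eqref{resheat}, the cases $k=n-1$ and $k=n-2$ therefore give
\begin{equation}\label{sums}
\sum_js_j=0,\qquad b_1(X,\rho^2)-b_1(M,\beta_M)=C\sum_js_j^2,
\end{equation}
with $C>0$. Furthermore,
\begin{equation}\label{allb}
\text{if all } s_j=0,\text{ then } b_i(M,\beta_M)=b_i(X,\rho^2)\text{ for }2i<n .
\end{equation}

\begin{proposition}\label{recover}
Suppose that $\E$ splits. If $n=6$, suppose also that $X$ has constant curvature one or that $\beta_M=\rho^2$ and $\C\xi$ is one of the summands. Then $\beta_M=\rho^2$ and
\[
a_i^0(M)=a_i^0(X)\qquad(2i<n).
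\]
\end{proposition}
\begin{proof}
By~\eqref{shift} and~\eqref{allb}, it is enough to show that $\beta_M=\rho^2$ and that all the $s_j$ vanish.

If $n\neq6$, the equality of the invariants $a_1^1$ gives $a_1^0(M)=a_1^0(X)$, by~\eqref{a01}. The second identity in~\eqref{sums} becomes $(\beta_M-\rho^2)\vol(X)=C\sum s_j^2$. Since $\beta_M\leq\rho^2$, both sides are zero.

Let $n=6$. If $\beta_M=\rho^2$ and $L_1=\C\xi$, we take $u_1=\xi$. Then $s_1=0$, and all the $s_j$ vanish by~\eqref{sums}. If $X$ has constant curvature one, then $\eps=1$ and $s_1=0$, and we must exclude the value $\beta_M=(\rho-1)^2=9/4$. The multiplicity of $x^2-\rho^2$ in $\Spec^0(\sn{6})$ is the central factorial polynomial $x(x^2-\frac14)(x^2-\frac94)/60$ (see~\cite{cf}). Integrating this against $e^{-tx^2}$ shows that the first three shifted heat invariants of $X$, per unit volume, are $1$, $-\frac54$ and $\frac9{32}$. From~\eqref{allb} we would then obtain
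\[
\frac{1}{\vol(X)}\sum_ia_i^0(M)t^i=e^{9t/4}\Big(1-\frac54t+\frac9{32}t^2\Big)+O(t^3)=1+t+O(t^3).
\]
By~\eqref{a2six}, $a_2^0(M)=0$ forces the scalar curvature to vanish. This contradicts $a_1^0(M)\neq0$.
\end{proof}

\begin{thm}\label{spherethm}
Let $X$ have dimension $n\geq2$ and constant curvature one. If $\Spec^1(M)=\Spec^1(X)$, then $M$ has constant curvature one. If $X$ is $\sn{n}$ or $\RP{n}$, then $M$ is isometric to $X$.
\end{thm}
\begin{proof}
The second assertion follows from the first by comparing volumes. For $n=2,3$ the first is contained in~\cite{tanno74}, so let $n\geq4$. By Lemmas~\ref{bundle} and~\ref{trivial}, $\E$ splits, and Proposition~\ref{recover} applies. In particular, so does Proposition~\ref{einstein}, whose notation we use. It suffices to prove that $\delta a_2^0=0$. Indeed, $M$ is then Einstein with the same constant and the same value of $\int|R|^2$ as $X$, so its Weyl tensor vanishes.

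For $n\geq5$ this equality is part of Proposition~\ref{recover}. Let $n=4$. By Lemma~\ref{bundle}, the heat traces of $M$ and $X$ on functions differ by a finite integer combination of exponentials. Comparing constant terms gives $\delta a_2^0\in16\pi^2\Z$. On the other hand $\delta\chi\leq2$ by Theorem~\ref{bs}, and so~\eqref{ES} and~\eqref{ES4} yield
\[
0\leq\delta a_2^0=\frac1{11}\Big(\frac5{12}E+\frac7{48}S\Big)\leq\frac{7}{11\cdot72}\Big(42E+\frac32S\Big)=\frac{28\pi^2}9\,\delta\chi<16\pi^2 .
\]
Hence $\delta a_2^0=0$.
\end{proof}

\section{Application to the other spaces}\label{other}

In this section $m\geq2$, and $\CP{m}$, $\HP{m}$ and $\OP$ are normalized to have sectional curvatures in $[1,4]$. Table~\ref{table} shows that they all satisfy (H), so the lemmas of Section~\ref{method} are available when $\Spec^1(M)=\Spec^1(X)$. For the last two spaces $\eps=1$, and $\E$ splits by Lemmas~\ref{bundle} and~\ref{trivial}. The complex case needs a separate argument.

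\subsection{Complex projective space}

Here $\rho=m$, $\B=\{m^2,(m-1)^2\}$ and $\eps=2$. The eigenvalues $x^2-m^2$ have $x-m$ even, while the eigenvalues $x^2-(m-1)^2$ have $x-m$ odd.

\begin{lemma}\label{cplemma}
If $\Spec^1(M)=\Spec^1(\CP{m})$, then $\beta_M=m^2$ and $\E$ splits, with $\C\xi$ as one of the summands.
\end{lemma}
\begin{proof}
If $\beta_M=m^2$, then $\C\xi\subset\E$ by Lemma~\ref{bundle}. Its orthogonal complement in $\E$ is preserved by parallel transport, and is trivial on $S^*\tM$ by Lemma~\ref{trivial}. It thus remains to rule out $\beta_M=(m-1)^2$.

In that case $e^{i\pi A}\equiv(-1)^{m+1}$. By Proposition~\ref{wave}, $\Phi^\pi=\mathrm{id}$ and the number $\alpha$ of conjugate times in $(0,\pi]$ satisfies
\begin{equation}\label{maslov}
i^\alpha=(-1)^{m+1}.
\end{equation}
Also, $e^{i\pi A'}-(-1)^{m+1}(1-2\Pi)$ is compact. By Proposition~\ref{wave}~(i), parallel transport around a closed geodesic of length $\pi$ is therefore $1-2\sigma(\Pi)$. This is a real orthogonal map fixing $\xi$. Hence $\E_\xi$ is the complexification of a real plane $F_\xi$ orthogonal to $\xi$.

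On one fibre of $S^*M$, these planes form a subbundle of the tangent bundle of $\sn{2m-1}$. It is trivial, as is any plane bundle over a sphere of dimension at least three. When $m$ is odd, $\sn{2m-1}$ does not have two pointwise independent vector fields~\cite{adams}. Thus $m$ is even, and~\eqref{maslov} gives $\alpha\equiv2\pmod 4$.

We claim that $H^2(\tM;\Z)=0$. Otherwise $\tM$ has the cohomology ring, and hence the homotopy type, of $\CP{m}$. Its loop space is then homotopy equivalent to $\sn{1}\times\Omega\sn{n+1}$, and has nonzero homology in every nonnegative degree congruent to $0$ or $1$ modulo $n=2m$. Now $\pi$ is a conjugate time of multiplicity $n-1$ along every geodesic. A geodesic joining two nonconjugate points of $\tM$ therefore has index at most $\alpha-n+1$ or at least $\alpha$. By Morse theory~\cite{milnor}, the homology of the loop space vanishes in the $n-2$ consecutive degrees $\alpha-n+2,\dots,\alpha-1$. These must be congruent to $2,\dots,n-1$, so $n$ divides $\alpha$. This is impossible, since $4$ divides $n$.

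Finally, $S^*\tM$ is simply connected, so the pullback of $F$ may be oriented. Rotation by a right angle in $F$ then commutes with parallel transport. Its two eigenbundles in $\E$ are trivial by Lemma~\ref{trivial} and the claim, and so $\E$ splits. Since $n\neq6$, Proposition~\ref{recover} gives $\beta_M=m^2$, a contradiction.
\end{proof}

\subsection{From the heat invariants to symmetry}

Proposition~\ref{recover} now applies to all three families. The passage from heat invariants to local symmetry follows Patodi~\cite{patodi} and Donnelly~\cite{donnelly}, except that in dimensions four and six the Euler characteristic has to replace an invariant which we have not recovered.

\begin{thm}\label{crossthm}
Let $X$ be $\CP{m}$, $\HP{m}$ or $\OP$. Any Riemannian manifold $M$ with $\Spec^1(M)=\Spec^1(X)$ is isometric to $X$.
\end{thm}
\begin{proof}
We use the notation of Appendix~\ref{appheat}. We have $\delta a_i^1=0$ for all $i$ and $\delta a_i^0=0$ for $2i<n$, and we first show that $M$ is locally symmetric.

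\emph{The case $n\geq8$.} By Proposition~\ref{einstein}, $M$ is Einstein, with the same constant and the same value of $\int|R|^2$ as $X$. From~\eqref{a3} we obtain $7D=24\,\delta I$ and $D=3\,\delta I$, where $D=\int_M|\nabla R|^2$. Thus $D=0$.

\emph{The case $X=\CP{3}$.} Proposition~\ref{einstein} applies as before. By~\eqref{a3},
\[
0=360\,\delta a_3^1=\frac23D-\frac{13}7\,\delta I ,
\]
so that $\delta I=\frac{14}{39}D$, and~\eqref{chi6} becomes $384\pi^3\delta\chi=\frac2{13}D$. Since $\delta\chi\leq0$ by Theorem~\ref{bs}, again $D=0$.

\emph{The case $X=\CP{2}$.} Here too $\delta\chi\leq0$, so~\eqref{ES4} gives $E=S=\delta\chi=0$. By~\eqref{ES}, $\delta a_2^0=0$, and thus $\delta\int|R|^2=0$. By Theorem~\ref{bs}, $M$ is simply connected and may be oriented to have signature one. Then $\int(|W^+|^2+|W^-|^2)$ and, by the signature formula, $\int(|W^+|^2-|W^-|^2)$ are the same as for $\CP{2}$. Hence $W^-=0$. A half conformally flat Einstein four-manifold with positive scalar curvature is symmetric, by Hitchin's theorem~\cite[Theorem~13.30]{besse}.

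In all cases $\tM$ is a compact symmetric space with periodic geodesic flow, and so it has rank one. To identify it, put $\nu=n-1$ and let $d=0,1,3,7$ for the sphere and the complex, quaternionic and Cayley spaces, respectively. Up to scale, the Jacobi operator $R_v$ of a unit vector has the eigenvalues $4$ and $1$ on $v^\perp$, with multiplicities $d$ and $\nu-d$. Thus
\[
\frac{\tr R_v^2}{(\tr R_v)^2}=\frac{\nu+15d}{(\nu+3d)^2}.
\]
This ratio is the same for $\tM$ and $X$, because $n(n+2)\tr R_v^2=|\Ric|^2+\frac32|R|^2$. Two different values $d,d'$ give the same ratio only if $\nu^2-(d+d')\nu-15dd'=0$. Among the dimensions in which both spaces exist, this happens only for the pair $\CP{8}$, $\OP$. Neither of these has a nontrivial smooth quotient, by the Lefschetz fixed point theorem. They are distinguished by the ratio of the first eigenvalue of $\Delta_1$ to the Einstein constant, which is $2$ and $4/3$, respectively.

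Therefore $\tM$ is homothetic to $X$. It has the same Einstein constant, and $\vol(M)=\vol(X)$, so $M$ is isometric to $X$.
\end{proof}

\subsection{The K\"ahler problem revisited}

On a K\"ahler manifold two of the three quadratic curvature integrals are controlled by Chern classes. This has long been used in the present problem, together with cohomological assumptions or with information on Betti numbers coming from the kernel of $\Delta_p$; see~\cite{li} and the references there. Completing the square makes these unnecessary, and so allows us to include $p=0$.

\begin{thm}\label{kahlerthm}
Let $m\geq2$ and $0\leq p\leq2m$, and suppose that $m=3$ or
\begin{equation}\label{pell}
3(m-p)^2\neq m(m+1).
\end{equation}
Then a K\"ahler manifold $M$ with $\Spec^p(M)=\Spec^p(\CP{m})$ is holomorphically isometric to $\CP{m}$.
\end{thm}
\begin{proof}
The two manifolds have the same dimension and volume. They also have the same total scalar curvature. This follows from~\eqref{a01}, since~\eqref{pell} says precisely that the coefficient in $a_1^p$ is nonzero. When $m=3$, condition~\eqref{pell} fails only for $p=1,5$, and there we use Theorem~\ref{crossthm} and the Hodge star instead.

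The eigenvalues of $\Delta_p$ on $\CP{m}$ are of the form $x^2-\beta$, with $x$ an integer and $\beta$ in a finite set~\cite{it}. Hence $e^{2\pi i(\Delta_p+1)^{1/2}}-1$ is compact on $M$, and $\Phi^{2\pi}=\mathrm{id}$. By Theorem~\ref{bs}, the compact K\"ahler manifold $\tM$ has cohomology ring $\Z[h]/(h^{m+1})$, with $h$ of degree two. Its holomorphic Euler characteristic is then one. As this is multiplicative under coverings, $M=\tM$.

Choose the sign of $h$ so that the K\"ahler class $[\omega]$ is a positive multiple of it. The identities
\[
\frac{[\omega]^m}{m!}=\vol(M)=\frac{\pi^m}{m!},\qquad
\frac{4\pi\,c_1[\omega]^{m-1}}{(m-1)!}=\int_M\tau=4m(m+1)\frac{\pi^m}{m!},
\]
where $\tau$ is the scalar curvature, give $[\omega]=\pi h$ and $c_1=(m+1)h$. The class $h$ is ample, so $M$ is biholomorphic to $\CP{m}$ by the theorem of Kobayashi and Ochiai~\cite{ko}.

The numbers $c_1^2[\omega]^{m-2}$ and $c_2[\omega]^{m-2}$ are thus those of the model. By Apte's formulae~\cite[Chapter~2]{besse}, they are fixed nonzero multiples of $\int(\tau^2-2|\Ric|^2)$ and $\int(\tau^2-4|\Ric|^2+|R|^2)$. In the notation of Appendix~\ref{appheat}, it follows that
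\[
\delta\int\tau^2=S,\qquad\delta\int|\Ric|^2=\frac S2,\qquad\delta\int|R|^2=S .
\]
When we substitute these in~\eqref{a2}, the last two terms cancel out separately, and we are left with
\[
0=\delta a_2^p=\frac1{60}\binom{2m}{p}S .
\]
So $\tau$ is constant and $\delta\int|R|^2=0$. Every K\"ahler metric satisfies $m(m+1)|R|^2\geq2\tau^2$, with equality exactly where the holomorphic sectional curvature is constant. We conclude that $M$ has constant holomorphic sectional curvature $4$, and the result follows since $M$ is simply connected.
\end{proof}

Condition~\eqref{pell} always holds for $p=0$, and the case $m=1$ is classical~\cite{bgm}.

\begin{corollary}
For every $m\geq1$, the spectrum of the Laplacian on functions determines $\CP{m}$ among K\"ahler manifolds.
\end{corollary}

The pairs not covered by Theorem~\ref{kahlerthm} are solutions of a Pell equation. The first ones are $(m,p)=(48,20)$, $(48,76)$, $(675,285)$ and $(675,1065)$.

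\appendix

\section{Heat invariants and relevant identities}\label{appheat}

We denote by $R$, $W$, $\Ric$ and $\tau$ the Riemann, Weyl, Ricci and scalar curvatures, with $R_{1212}=1$ on the unit sphere and $|R|^2=R_{ijkl}R_{ijkl}$. For any quantity $F$ we write $\delta F=F(M)-F(X)$.

\subsection{Invariants of order at most four}

For $n\geq4$, Patodi's formulae~\cite{patodi} read
\begin{equation}\label{a01}
a_0^p=\binom np\vol,\qquad a_1^p=\left[\frac16\binom np-\binom{n-2}{p-1}\right]\int\tau
\end{equation}
and
\begin{equation}\label{a2}
\begin{split}
a_2^p={}&\frac1{360}\binom np\int\big(5\tau^2-2|\Ric|^2+2|R|^2\big)\\
&-\frac1{12}\binom{n-2}{p-1}\int\big(2\tau^2-6|\Ric|^2+|R|^2\big)\\
&+\frac12\binom{n-4}{p-2}\int\big(\tau^2-4|\Ric|^2+|R|^2\big).
\end{split}
\end{equation}
In dimension six $|R|^2=|W|^2+|\Ric|^2-\tau^2/10$, and so
\begin{equation}\label{a2six}
360\,a_2^0=\int\Big(2|W|^2+\frac{24}5\tau^2\Big)\qquad(n=6).
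\end{equation}
When $X$ has constant scalar curvature $\tau_X$ we put
\[
S=\int_M(\tau-\tau_X)^2,\qquad E=\int_M\Big|\Ric-\frac\tau n g\Big|^2 .
\]

\begin{proposition}\label{einstein}
Let $X$ be Einstein, $n\geq4$, and $\delta a_0^0=\delta a_1^0=\delta a_2^1=0$. Then
\begin{align}
(15-n)\,\delta a_2^0&=\frac5{12}E+\Big(\frac1{24}+\frac5{12n}\Big)S,\label{ES}\\
352\pi^2\,\delta\chi&=42E+\frac32S\qquad\text{if }n=4.\label{ES4}
\end{align}
If also $\delta a_2^0=0$, then $M$ is Einstein with the same constant as $X$, and $\delta\int|R|^2=0$.
\end{proposition}
\begin{proof}
We have $\delta\int\tau^2=S$ and $\delta\int|\Ric|^2=E+S/n$. By~\eqref{a2},
\[
a_2^1+(15-n)a_2^0=\int\Big(\frac1{24}\tau^2+\frac5{12}|\Ric|^2\Big),
\]
which gives~\eqref{ES}. For $n=4$ the Gauss--Bonnet formula $32\pi^2\chi=\int(\tau^2-4|\Ric|^2+|R|^2)$ yields $180a_2^1+352\pi^2\chi=\int(42|\Ric|^2-9\tau^2)$, and hence~\eqref{ES4}. If $\delta a_2^0=0$, then $E=S=0$ by~\eqref{ES}, and~\eqref{a2} with $p=0$ gives $\delta\int|R|^2=0$.
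\end{proof}

\subsection{Invariants of order six on Einstein manifolds}

Suppose that $\Ric=\lambda g$, and let
\[
D=\int|\nabla R|^2,\qquad I=\int R_{ijkl}R_{klab}R_{abij},\qquad J=\int R_{ikjl}R_{kalb}R_{aibj}.
\]
We write $\simeq$ for equality up to a linear combination of $\lambda^3\vol$ and $\lambda\int|R|^2$ whose coefficients depend only on $n$. Gilkey's formula~\cite{gilkey} (see also~\cite{vassilevich}, and~\cite{sakai} for functions) gives, after integration by parts,
\[
7!\,a_3^0\simeq-3D+\frac{44}9I+\frac{80}9J,\qquad 360\,(a_3^1-na_3^0)\simeq4D-6I-12J .
\]
We eliminate $J$ by means of Lichnerowicz's identity $D=I+4J-2\lambda\int|R|^2$, and obtain
\begin{equation}\label{a3}
7!\,a_3^0\simeq-\frac79D+\frac83I,\qquad360\,(a_3^1-na_3^0)\simeq D-3I .
\end{equation}
In the same way, the Gauss--Bonnet formula in dimension six~\cite{sakai} becomes
\begin{equation}\label{chi6}
384\pi^3\chi\simeq4I-8J\simeq6I-2D .
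\end{equation}

\section{Eigenvalues on one-forms}\label{apptable}

The values in Table~\ref{table} follow from~\cite{it} for $\sn{n}$ and $\CP{m}$, from~\cite{tsukamoto} for $\HP{m}$, and from~\cite{mashimo} for $\OP$. On $\CP{m}$ the complex structure maps the eigenforms of the first row onto those of the second, which is why $\eps=2$.

\begin{table}[ht]
\caption{The eigenvalues $x^2-\beta$ of $\Delta_1$, with $k=1,2,\dots$.}\label{table}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|l|l|l|l|}
\hline
$X$&$\rho$&$\eps$&type&eigenvalue&$x$&$\beta$\\
\hline
$\sn{n}$&$\frac{n-1}2$&$1$&exact&$k(k+n-1)$&$\rho+k$&$\rho^2$\\
&&&coexact&$(k+1)(k+n-2)$&$\rho+k$&$(\rho-1)^2$\\
\hline
$\CP{m}$&$m$&$2$&exact&$4k(k+\rho)$&$\rho+2k$&$\rho^2$\\
&&&coexact&$4k(k+\rho)$&$\rho+2k$&$\rho^2$\\
&&&coexact&$4(k+1)(k+\rho)$&$\rho+2k+1$&$(\rho-1)^2$\\
\hline
$\HP{m}$&$2m+1$&$1$&exact&$4k(k+\rho)$&$\rho+2k$&$\rho^2$\\
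&&&coexact&$4k(k+\rho)+8$&$\rho+2k$&$\rho^2-8$\\
&&&coexact&$4(k+1)(k+\rho)$&$\rho+2k+1$&$(\rho-1)^2$\\
\hline
$\OP$&$11$&$1$&exact&$4k(k+\rho)$&$\rho+2k$&$\rho^2$\\
&&&coexact&$4k(k+\rho)+24$&$\rho+2k$&$\rho^2-24$\\
&&&coexact&$4(k+1)(k+\rho)$&$\rho+2k+1$&$(\rho-1)^2$\\
\hline
\end{tabular}
\end{table}

\end{document}
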